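\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\reslin}{\mathrm{Res}(\oplus)}
\newcommand{\Succ}{\mathrm{Succ}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\codim}{\mathrm{codim}}
\newcommand{\Fam}{\mathcal{F}}

\title{Short Proofs in Resolution over Parities Need Not Be Narrow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ben-Sasson and Wigderson \cite{BW01} proved that short resolution proofs can be made narrow. An analogue for resolution over parities, $\reslin$, would turn the known width lower bounds for this system into size lower bounds. Without one, a line of work including that of Bhattacharya and Chattopadhyay \cite{BC25} obtained size lower bounds under a restriction on depth. Braun \cite{Bra26} and Pang \cite{Pan26} recently removed that restriction by algebraic means. Pang relates size to polynomial calculus degree, which can be much smaller than width, so the question about width remained.

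We show that $\reslin$ has no such size-width relation. For every $\epsilon>0$ there are constant-width CNFs in $N$ variables that have polynomial-size $\reslin$ refutations, although every refutation has width at least $N^{1-\epsilon}$. There are also CNFs of polylogarithmic width that have quasi-polynomial-size refutations and require width $\Omega(N)$, the maximum possible up to a constant factor.

Our formulas come from a nested version of the coloured polynomial local search principle, condensed by a sparse linear substitution. The main ingredient is an adversary that commits to only slightly more information than the prover remembers.
\end{abstract}

\tableofcontents

\section{Introduction}

Many size lower bounds for resolution are proved in two steps. One first shows, by an adversary argument, that every refutation contains a wide clause. One then applies the theorem of Ben-Sasson and Wigderson \cite{BW01}: if a $k$-CNF in $N$ variables has a refutation of size $S$, then it has one of width
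\begin{equation}\label{eq:bw}
k+O\big(\sqrt{N\log S}\big).
\end{equation}
In particular, linear width implies exponential size. Bonet and Galesi \cite{BG01} showed that \eqref{eq:bw} is essentially tight.

Itsykson and Sokolov \cite{IS14} introduced $\reslin$, in which the lines are disjunctions of linear equations over $\F$. The width of a line is the rank of its linear forms. The first step of the programme carries over to this system. For example, Alekseev and Itsykson \cite{AI25} showed that resolution width lifts to $\reslin$ width through any stifling gadget. The second step is known for tree-like proofs \cite{GK18}. For DAG-like proofs, Khaniki \cite{Kha22} proved a width bound of $O(\sqrt{(N+S)\log S})$ for a variant of the system, which says nothing once $S$ is quadratic in $N$.

Size lower bounds were therefore obtained by combining adversary strategies with random walks on the proof. This worked for regular proofs \cite{EGI24,BCD24}, then for proofs of slightly superlinear depth \cite{AI25,EI25}, and finally for proofs of nearly quadratic depth \cite{BC25,BI25,IPS26}. The last of these papers assumes nothing about the base formula except large resolution width. In 2026 Braun \cite{Bra26} proved an exponential lower bound with no restriction on depth. Pang \cite{Pan26} then proved the analogue of \eqref{eq:bw} with polynomial calculus degree over $\F$ in place of width.

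Degree is at most a constant multiple of width, so a size-width relation would strengthen Pang's theorem. It would also remove the depth restriction from the lower bounds above whenever the width is large enough. We prove that the relation is false, and that it fails by almost as much as it could.

\begin{theorem}\label{thm:poly}
For every $\epsilon\in(0,1)$ there is $k=O(1/\epsilon^2)$ such that, for all large $N$, there is an unsatisfiable $k$-CNF $\Psi$ in $N$ variables with the following properties.
\begin{enumerate}
\item $\Psi$ has a $\reslin$ refutation of size $N^{O(1/\epsilon)}$.
\item Every $\reslin$ refutation of $\Psi$ has width at least $N^{1-\epsilon}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:linear}
For all large $N$ there is an unsatisfiable CNF $\Psi$ in $N$ variables, with clauses of width $O(\log^4N)$, with the following properties.
\begin{enumerate}
\item $\Psi$ has a $\reslin$ refutation of size $2^{O(\log^4N)}$.
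\item Every $\reslin$ refutation of $\Psi$ has width $\Omega(N)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:poly} rules out every width bound of the form $N^{1-\delta}(k+\log S)^{O(1)}$ with $\delta>0$. Theorem~\ref{thm:linear} shows that even linear width does not imply size $\exp(N^{\Omega(1)})$. Hence degree cannot be replaced by width in Pang's theorem, and a size lower bound cannot be drawn from a width lower bound without further information about the formula. We know of no earlier example that exceeds the bound \eqref{eq:bw} in $\reslin$.

These theorems have limits. They give no new size lower bound. The formulas are obtained by the probabilistic method, and they have many more clauses than variables. We do not settle whether width controls size for CNFs with $O(N)$ clauses, or whether linear width is compatible with polynomial size.

\subsection{Brief Overview of Our Technique}

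Take a formula with a short resolution refutation and replace each of its many variables by a sparse parity of only $N$ new variables. The refutation remains short in $\reslin$. One hopes that an adversary for the old formula still works, because small sets of the parities are linearly independent.

The obstacle is that an adversary must commit to the consequences of what the prover remembers. In the standard examples with short proofs and large width, $w$ remembered facts force about $w^2$ variables. These must be independent after the substitution, so $N\ge w^2$, and we are back at \eqref{eq:bw}.

We design a formula in which $w$ remembered facts force only $O(R^2w)$ variables, for a parameter $R\ge2$. Its refutation has size about $N^{O(\log N/\log R)}$ before the substitution. The formula has $\log w/\log R$ levels, and one step at a level requires a complete run of the level below. We then show that the adversary survives both the substitution and arbitrary parity queries.

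\subsection{Some Other Related Work}

A single level of our formula is a version of the coloured polynomial local search principle of Kraj\'{\i}\v{c}ek, Skelley and Thapen \cite{KST07}. Thapen \cite{Tha16} used it to prove a trade-off between length and width in resolution. Reducing the number of variables by a sparse linear substitution is the hardness condensation of Razborov \cite{Raz16}; see also \cite{BN20}. Supercritical trade-offs for $\reslin$ appear in \cite{CD25,IK26,IPS26}. They concern size and depth.

Our handling of parity queries adapts the safe systems and closures of Efremenko, Garl\'{\i}k and Itsykson \cite{EGI24}, together with the stifling gadgets of Chattopadhyay, Mande, Sanyal and Sherif \cite{CMSS23}, in the way they are used in \cite{AI25,BC25}. The new elements are the nested formula, its adversary (Section~\ref{sec:base}), and the second property in Lemma~\ref{lem:condense}, which lets the adversary use a gadget that is stifling for only one output value.

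\section{Preliminaries}

\subsection{General Notation}

Logarithms are to base $2$. We identify a linear form in $X_1,\dots,X_N$ with a vector in $\F^N$. For a nonempty affine space $A\subseteq\F^N$, let $W(A)$ be the space of linear forms that are constant on $A$. Thus $\dim W(A)=\codim A$, and $A\subseteq A'$ implies $W(A')\subseteq W(A)$.

We use Rado's theorem \cite{Rad42}: finite sets $E_1,\dots,E_r$ of vectors have linearly independent representatives $e_i\in E_i$ if and only if $\bigcup_{i\in I}E_i$ has rank at least $|I|$ for every $I\subseteq[r]$.

\subsection{Resolution over Parities}

A \emph{linear clause} is a disjunction of linear equations over $\F$. The assignments that falsify it form an affine space, its \emph{falsifying space}. There are two rules.
\begin{itemize}
\item \textbf{Weakening:} from a linear clause, derive any linear clause that it implies.
\item \textbf{Resolution:} from $C\vee(\ell=0)$ and $C'\vee(\ell=1)$, derive $C\vee C'$.
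\end{itemize}
A refutation of a CNF derives the empty clause from the clauses of the CNF. Its \emph{size} is the number of lines. Its \emph{width} is the largest rank of the set of linear forms in a line. The rank is at most the number of equations, so our lower bounds also hold if width counts equations.

Let $A$ be the falsifying space of a derived line. After a weakening step, $A$ is contained in the falsifying space of the premise. After a resolution step on $\ell$, each of the two sets $A\cap\{\ell=\gamma\}$ is contained in the falsifying space of a premise. We say that an affine space is \emph{refuted} once a line with that falsifying space has been derived.

\begin{fact}\label{fact:tree}
Let $A$ be a nonempty affine space, and consider a parity decision tree with $s$ leaves. Suppose that, for each leaf, the points of $A$ that reach it lie in a single refuted space. Then $A$ can be refuted with $O(s)$ further lines.
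\end{fact}

\begin{proof}
Remove the queries whose answer is the same for all points of $A$ that reach them. Derive the line for each remaining leaf by weakening, and the line for each remaining internal node by resolution.
\end{proof}

\subsection{Parameters}\label{sec:params}

The construction depends on $N$, on integers $R\ge2$ and $\theta\ge1$, and on a real number $\beta$. Put
\[
b=2\theta+3,\qquad t=\Big\lfloor\frac{\beta N}{b}\Big\rfloor,\qquad m=\Big\lfloor\frac{t}{1000R^2}\Big\rfloor,\qquad P=N^4,
\]
\[
M=\Big\lceil N^{13\log N/\log R}\Big\rceil,\qquad
\Delta=\Big\lceil\frac{4\log(MN^6)}{\log(1/\beta)}\Big\rceil .
\]
The parameters are \emph{admissible} if $N$ exceeds a large absolute constant and
\[
m\ge1,\qquad N^{-1/2}\le\beta\le2^{-10},\qquad \Delta\le\sqrt N,\qquad
\big(\Delta\sqrt\beta\le\tfrac15\ \text{ or }\ b\ge\log M\big).
\]
We assume this throughout. Both main theorems are cases of the following one.

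\begin{theorem}\label{thm:general}
For admissible parameters there is a CNF $\Psi$ in $N$ variables, with clauses of width at most $6b\Delta$, such that $\Psi$ has a $\reslin$ refutation of size $O(MN2^{8b\Delta})$ and every $\reslin$ refutation of $\Psi$ has width at least $\theta m$.
\end{theorem}

\section{A More Detailed Overview}

\paragraph{One level.} Consider a long layered graph in which every node has $K$ \emph{flags}, one for each colour, and a pointer to the next layer. All flags of the start node are true. A true flag is inherited along the pointer. Each final node names a colour whose flag there is false.

A short refutation follows the pointers and remembers that all flags of the current node are true. A prover with memory $w<K$ cannot do this. He can, however, hold $w/2$ true flags of one node and the next $w/2$ pointers. This forces $w^2/4$ flags.

\paragraph{Making steps expensive.} We replace the pointer of each node $u$ by a whole graph of the same kind, whose nodes have $R$ times fewer flags. Each final node $v$ of this inner graph names a successor of $u$. A flag of $u$ passes to that successor when four specified flags of $v$ are true. To carry all flags of $u$ one step forward, the prover must now account for many flags of $v$. We repeat the replacement until a node has only $R$ flags.

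\paragraph{Preventing reuse.} The prover may run the inner graph several times and so obtain several successors of the same $u$. If he could, his gains would multiply across the levels. We prevent this by separating two cases.

If $v$ has few true flags, an expansion property ensures that it passes on even fewer. If $v$ has many, the adversary makes \emph{all} true flags of $u$ true at the successor. She can then send every later run with many true flags to that same successor. In neither case is the number of true flags in final nodes amplified, and only those flags affect the next level.

\paragraph{Parity queries.} A flag will be true when $b$ linear forms all vanish. A conjunction of true flags is then an affine space, which keeps the refutation short. The adversary can make a flag false even when some of its forms are constrained. To make it true, she needs all its forms to be free. She therefore makes flags true only in batches, at the moment when she chooses a new node. Among the many available nodes, she picks one whose flags are independent of everything fixed so far.

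\section{Organization of the Rest of the Paper}

Section~\ref{sec:condense} constructs the linear substitution. Section~\ref{sec:cnf} describes the CNF, and Section~\ref{sec:upper} gives its short refutation. Section~\ref{sec:base} develops the adversary for the formula before the substitution and uses no linear algebra. Section~\ref{sec:width} combines it with Section~\ref{sec:condense} to prove the width lower bound. Section~\ref{sec:final} chooses the parameters.

\section{The Condensing Lemma}\label{sec:condense}

We assign $b$ linear forms to each element of a set of \emph{blocks}. For a set $D$ of blocks, $V_D$ denotes the span of their forms. A \emph{batch family} is a sequence $(Y_p)_{p\in[P]}$ of pairwise disjoint sets, each of at most $t$ blocks.

\begin{lemma}[Condensing Lemma]\label{lem:condense}
Suppose we are given at most $M$ blocks and a collection $\Fam$ of at most $2^{N^2}$ batch families. One can assign to each block $b$ linear forms, each in at most $\Delta$ variables, so that the following hold.
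\begin{description}
\item[(E1)] The forms of any $t$ or fewer blocks are linearly independent.
\item[(E2)] Let $(Y_p)\in\Fam$, and let $U$ be a space of forms with $\dim U\le bt$. Then more than $P/2$ indices $p$ have this property: for every set $Z$ of at most $m$ blocks that is disjoint from $Y_p$,
\begin{equation}\label{eq:good}
\dim(U+V_Z+V_{Y_p})\ \ge\ \dim(U+V_Z)+b|Y_p|-|Z|.
\end{equation}
\end{description}
\end{lemma}

We call such an index \emph{good} for $U$. Taking $Z=\emptyset$ shows that the forms of a good batch are independent modulo $U$.

A \emph{pick} is a uniformly random unit vector of $\F^N$. Each form will be the sum of $\Delta$ picks, with all picks independent.

\begin{lemma}\label{lem:picks}
\begin{enumerate}
\item A sum of $h\ge1$ picks equals a given vector with probability at most $(4h/N)^{h/2}$.
\item A sum of $\Delta$ picks lies in a given subspace of dimension at most $3\beta N$ with probability at most $\beta^{\Delta/4}$, and $\beta^{\Delta/4}\le1/(MN^6)$.
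\end{enumerate}
\end{lemma}

\begin{proof}
For the first part we may assume $h\le N$. Add the picks one at a time to the given vector. If the result is zero, then the Hamming weight never exceeds $h$, and at least $h/2$ steps decrease it. When the weight is at most $h$, a step decreases it with probability at most $h/N$. There are at most $2^h$ choices for the set of decreasing steps, so the probability is at most $2^h(h/N)^{h/2}$.

For the second part, let the subspace have dimension $d$. Choose $N-d$ unit vectors that span a complement. Fix which $h$ of the picks fall among these vectors, and fix the values of the other picks. The sum lies in the subspace only if the $h$ picks add up to one particular vector. By the first part, the probability is at most
\[
\sum_{h=0}^{\Delta}\binom{\Delta}{h}\Big(\frac dN\Big)^{\Delta-h}\Big(\frac{4\Delta}{N}\Big)^{h/2}
=\Big(\frac dN+2\sqrt{\frac\Delta N}\Big)^{\Delta}.
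\]
By admissibility, the base is at most $3\beta+2\sqrt\beta\le3\sqrt\beta\le\beta^{1/4}$. The last inequality of the lemma follows from the definition of $\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:condense}]
We show that each property fails with probability $o(1)$.

\emph{Property (E1).} Let $h_0=\lfloor\sqrt\beta N/4\rfloor$, so that $h_0\ge\sqrt\beta N/5$. Consider a set of $j\ge1$ forms taken from at most $t$ blocks.

If $j\Delta\le h_0$, these forms sum to zero with probability at most $\beta^{j\Delta/4}\le(MN^6)^{-j}$. There are at most $(Mb)^j$ such sets and $b\le N$, so the total over all $j$ is $o(1)$.

If $\Delta\sqrt\beta\le1/5$, then $j\Delta\le\beta N\Delta\le h_0$ always holds, and we are done. Otherwise $b\ge\log M$. For $j\Delta>h_0$, condition on all but $h_0$ of the picks. The sum is zero with probability at most $\beta^{h_0/4}\le2^{-16\beta N}$, where we used $\sqrt\beta\le1/32$. There are at most $M^t2^{bt}\le2^{2\beta N}$ sets of forms to consider, so again the total is $o(1)$.

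\emph{Property (E2).} Fix the family and $U$. Suppose at least $P/2$ indices are not good, and choose for each of them a set $Z_p$ violating \eqref{eq:good}. Draw an arc from $p$ to $p'$ when $Z_p$ meets $Y_{p'}$. The batches are disjoint, so every out-degree is at most $m$. By Tur\'an's theorem, these indices contain an independent set of size at least $P/(2(2m+1))\ge N^3/2$.

Put $r=\lceil N^3/2\rceil$. It suffices to bound the probability that, for some set $I$ of $r$ indices, each $p\in I$ has a violating set disjoint from $\bigcup_{p'\in I}Y_{p'}$. Fix $I$ and condition on all forms outside these $r$ batches. The $r$ events are then independent.

To bound one of them, fix $Z$ and reveal the at most $N$ forms of $Y_p$ one at a time. The space spanned by $U$, $V_Z$ and the forms revealed so far has dimension at most $3bt\le3\beta N$. By Lemma~\ref{lem:picks}, each new form fails to increase this dimension with probability at most $1/(MN^6)$. A violation needs at least $|Z|+1$ failures. So the event for $p$ has probability at most
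\[
\sum_{z=0}^{m}M^z\,(MN^5)^{-(z+1)}\le N^{-5}.
\]
The union bound over $I$ gives $P^rN^{-5r}=N^{-r}$. There are at most $2^{N^2}$ subspaces $U$ and at most $2^{N^2}$ families, and $2^{2N^2}N^{-r}=o(1)$.
\end{proof}

\section{Description of the CNF}\label{sec:cnf}

Let $L$ be the least integer with $R^L>2m$. Put
\[
K_j=R^j,\qquad K=K_L,\qquad \tau_j=\frac{K_j}{200R},\qquad \Lambda=2m+2 .
\]
Then $2m<K\le2mR$, $\ \sum_{j\le L}K_j\le2K\le t$, and $L\le\log N/\log R$.

\subsection{Walks}

A \emph{walk} has a level $j\in[L]$ and a finite set $O$ of \emph{outputs}. Its nodes are:
\begin{itemize}
\item one \emph{start node}, at time $0$;
\item at each time $1,\dots,\Lambda-1$, one node for each \emph{name} $p\in[P]$;
\item at time $\Lambda$, one \emph{final node} for each name $p\in[P]$ and each output $o\in O$.
\end{itemize}
For a non-final node $u$, let $\Succ(u)$ be the set of nodes of the same walk at the next time.

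There is one walk of level $L$, the \emph{top walk}, with output set $[K]$. Every non-final node $u$ of level $j\ge2$ \emph{owns} a separate walk of level $j-1$, with output set $\Succ(u)$. The \emph{ancestors} of a node are the owner of its walk, the owner of that node's walk, and so on.

\subsection{The Base Formula}

There are two kinds of Boolean variables.
\begin{itemize}
\item A node $u$ of level $j$ other than a start node has a \emph{flag} $z(u,c)$ for each \emph{colour} $c\in[K_j]$. For a start node, $z(u,c)$ denotes the constant true.
\item Let $u$ be a non-final node of level $1$, and list $\Succ(u)$ as $u^{(1)},\dots,u^{(n)}$. Then $u$ has \emph{switches} $r(u,2),\dots,r(u,n)$. We let $r(u,1)$ denote true and $r(u,n+1)$ denote false. The intended meaning of $r(u,i)$ is that $u$ points to $u^{(i')}$ for some $i'\ge i$.
\end{itemize}
Flags and switches are our \emph{blocks}. A walk of level $j$ has at most $KP^{L-j}$ outputs. So there are at most $L(\Lambda P)^{L-1}$ walks, each with at most $2N^{4L+1}$ nodes, and each node has at most $2N^{4L+1}$ blocks. The numbers of nodes and of blocks are therefore at most $N^{13L}\le M$.

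\begin{lemma}\label{lem:gamma}
For $2\le j\le L$ there are nonempty sets $\Gamma_j(c)\subseteq[K_{j-1}]$, one for each $c\in[K_j]$ and each of size at most $4$, such that every $Q\subseteq[K_{j-1}]$ with $|Q|<\tau_{j-1}$ contains $\Gamma_j(c)$ for at most $|Q|/2$ colours $c$.
\end{lemma}

\begin{proof}
Write $n=K_{j-1}$, and let each $\Gamma_j(c)$ consist of four independent uniform elements of $[n]$. Fix $1\le q<\tau_{j-1}$ and put $h=\lfloor q/2\rfloor+1$. The probability that some set of size $q$ contains $\Gamma_j(c)$ for $h$ colours is at most
\[
\binom nq\binom{Rn}{h}\Big(\frac qn\Big)^{4h}
\le\Big(\frac{en}{q}\Big)^{2h}\Big(\frac{2eRn}{q}\Big)^{h}\Big(\frac qn\Big)^{4h}
=\Big(\frac{2e^3Rq}{n}\Big)^{h}\le4^{-h}.
\]
Each $h\ge1$ arises from at most two values of $q$, so the sum is at most $2/3$.
\end{proof}

The base formula has the following axioms.
\begin{description}
\item[(A1)] For each non-final node $u$ of level $1$, each $i\le|\Succ(u)|$ and each $c\in[K_1]$,
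\[
z(u,c)\wedge r(u,i)\wedge\neg r(u,i+1)\ \to\ z(u^{(i)},c).
\]
\item[(A2)] For each non-final node $u$ of level $j\ge2$, each final node $v$ of the walk owned by $u$, with output $u'$, and each $c\in[K_j]$,
\[
z(u,c)\wedge\bigwedge_{c'\in\Gamma_j(c)}z(v,c')\ \to\ z(u',c).
\]
\item[(A3)] For each final node $v$ of the top walk, with output $c$, the axiom $\neg z(v,c)$.
\end{description}
Each axiom mentions at most six blocks.

\subsection{The Batch Families}\label{sec:batches}

A family in $\Fam$ is specified by the following data:
\begin{itemize}
\item a non-final node $u_1$ of level $1$, whose ancestors we call $u_2,\dots,u_L$;
\item a number $I\le L$ such that $u_1,\dots,u_{I-1}$ all have time $\Lambda-1$;
\item if $u_I$ has time $\Lambda-1$, an output $o$ of the walk containing $u_I$;
\item sets of colours $T_i\subseteq[K_i]$ for $i\le I$.
\end{itemize}
For $p\in[P]$, let $u_I^p$ be the node of $\Succ(u_I)$ with name $p$ and, if it is final, with output $o$. For $i<I$, let $u_i^p\in\Succ(u_i)$ be the final node with name $p$ and output $u_{i+1}^p$. Put
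\[
Y_p=\{z(u_i^p,c):\ i\le I,\ c\in T_i\}.\]
These sets are pairwise disjoint and have size at most $2K\le t$. There are at most $ML(M+K+1)2^{2K}\le2^{N^2}$ families.

\subsection{The Condensed CNF}

Assign forms to the blocks by Lemma~\ref{lem:condense}. A point $a\in\F^N$ gives every block a truth value as follows.
\begin{itemize}
\item A flag is true if all $b$ of its forms vanish at $a$.
\item A switch is true if a majority of its $b$ forms equal $1$ at $a$.
\end{itemize}
The \emph{support} of an axiom is the set of variables $X_i$ that occur in the forms of its blocks. It has size at most $6b\Delta$. For each axiom and each assignment to its support that violates it, $\Psi$ contains the clause that excludes this assignment.

\section{A Short Refutation}\label{sec:upper}

\begin{lemma}\label{lem:upper}
$\Psi$ has a $\reslin$ refutation of size $O(MN2^{8b\Delta})$.
\end{lemma}

\begin{proof}
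For a node $u$, let $C(u)$ be the set of points at which all flags of $u$ and of its ancestors are true. This is a linear subspace. For the start node of the top walk it is all of $\F^N$. We refute every $C(u)$ using Fact~\ref{fact:tree}.

We use two kinds of subtrees. Suppose that all points reaching some node of a tree violate one fixed axiom. To \emph{finish} there means to query the support of that axiom. Every nonempty leaf then lies in the falsifying space of a clause of $\Psi$.

To \emph{test} a node $u'$ means to query the forms of its flags in turn, stopping at the first answer $1$. We test $u'$ only when $C(u')$ has been refuted and all flags of the ancestors of $u'$ are known to be true. If all answers are $0$, we are inside $C(u')$. Otherwise we have found a false flag $z(u',c)$. In each use below this violates a specific axiom, and we finish.

If $v$ is a final node of the top walk, every point of $C(v)$ violates (A3), so we finish at once. It remains to prove the following claim.

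\emph{Claim.} Once $C(v)$ has been refuted for all final nodes $v$ of a walk, we can refute $C(u)$ for all nodes $u$ of that walk.

We use induction on the level, and within a walk we proceed by decreasing time. So assume that $C(u')$ has been refuted for all $u'\in\Succ(u)$.

Suppose $u$ has level at least $2$. Let $v$ be a final node of the walk owned by $u$, with output $u'$. We refute $C(v)$ by testing $u'$, since a false flag of $u'$ violates (A2). By the induction on the level, we can then refute the space of the start node of that walk. This space equals $C(u)$.

Suppose $u$ has level $1$, and let $n=|\Succ(u)|$. Put $C(u,1)=C(u)$. For $2\le i\le n$ and $\gamma\in\F^b$ with majority $1$, let $C(u,i,\gamma)$ be the part of $C(u)$ on which the forms of $r(u,i)$ take the values $\gamma$. It is nonempty by (E1). We refute these spaces in decreasing order of $i$. If $i<n$, query the forms of $r(u,i+1)$. If that switch is true, we are inside a space already refuted. If it is false, or if $i=n$, test $u^{(i)}$; a false flag now violates (A1). This proves the claim.

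We have refuted at most $M+M2^b$ spaces. Each tree has at most $2^b(Kb+1)2^{6b\Delta}$ leaves, and $Kb\le N$. The size bound follows.
\end{proof}

\section{An Adversary for the Base Formula}\label{sec:base}

The adversary maintains a set $T$ of flags that she regards as true. She also maintains a partial map $\pi$, which sends some non-final nodes $u$ of level $1$ to elements of $\Succ(u)$. Write $T(u)=\{c:z(u,c)\in T\}$. For a start node, $T(u)$ is the set of all colours of its level. A final node $v$ of level $j<L$ is \emph{heavy} if $|T(v)|\ge\tau_j$, and \emph{light} otherwise.

Consider three rules for adding flags to $T$. In the last two, $u$ has level $j\ge2$, and $v$ is a final node of the walk owned by $u$, with output $u'$.
\begin{description}
\item[(R1)] If $\pi(u)=u'$ and $c\in T(u)$, add $z(u',c)$.
\item[(R2)] If $\Gamma_j(c)\subseteq T(v)$ and $c\in T(u)$, add $z(u',c)$.
\item[(R3)] If $v$ is heavy and $c\in T(u)$, add $z(u',c)$.
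\end{description}
The first two rules mirror the axioms. The third is a voluntary commitment of the adversary. All three are monotone in $T$ and $\pi$. A flag is \emph{supported} if it is the conclusion of a rule whose premises hold.

\begin{definition}
The pair $(T,\pi)$ is a \emph{configuration} if $T$ is closed under the three rules and the following hold.
\begin{description}
\item[(C1)] Any two heavy final nodes of the same walk have the same output.
\item[(C2)] If $v$ is a final node of the top walk with output $c$, then $c\notin T(v)$.
\end{description}
Its \emph{cost} is $|\dom\,\pi|$ plus the number of unsupported flags in $T$.
\end{definition}

The empty pair is a configuration. Conditions (C1) and (C2) are preserved when $T$ shrinks. So if $(T,\pi)$ is a configuration, $T_0\subseteq T$, and $\pi'$ is a restriction of $\pi$, then the closure $T'$ of $T_0$ under the rules for $\pi'$ satisfies $T'\subseteq T$, and $(T',\pi')$ is a configuration.

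We say that there is a \emph{link} from $u$ to $u'$ if $\pi(u)=u'$, or if the walk owned by $u$ has a heavy final node with output $u'$. By (C1), each node has at most one outgoing link. By (R1) and (R3), a link from $u$ to $u'$ implies $T(u)\subseteq T(u')$.

\subsection{Few Flags Are Forced}

\begin{lemma}\label{lem:count}
Let $(T,\pi)$ be a configuration of cost at most $s$, where $s\le2m$. Then $|T|\le401R^2s$. Moreover, $|T(u)|\le s<K$ for every node $u$ of the top walk at time $\Lambda-1$.
\end{lemma}

\begin{proof}
Call a flag of $T$ \emph{primary} if it is unsupported, or if it is supported by (R2) with $v$ light. Every other flag $z(u',c)\in T$ is \emph{copied}: there is a link from some $u$ to $u'$ with $c\in T(u)$.

At level $j$, let $s_j$ be the number of unsupported flags of $T$, let $g_j$ be the number of primary flags, and let $f_j$ be the number of flags of $T$ at final nodes. Put $f_0=0$. By Lemma~\ref{lem:gamma}, a light node $v$ supports at most $|T(v)|/2$ flags. Hence
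\begin{equation}\label{eq:primary}
g_j\le s_j+f_{j-1}/2 .
\end{equation}
There are at most $s$ links at level $1$. At level $j\ge2$ the number of links is at most the number of heavy nodes at level $j-1$. This is at most $f_{j-1}$, and also at most $f_{j-1}/\tau_{j-1}$.

We prove by induction on $j$ that $f_j\le g_j\le s_1+\dots+s_j$. The second inequality follows from \eqref{eq:primary} and the induction hypothesis. For the first, note that level $j$ has at most $s<\Lambda-1$ links. Fix a time $t_0\in\{\Lambda-1,\Lambda\}$, and take a flag of $T$ at level $j$ and time $t_0$. As long as the current flag is not primary, pass to the flag from which it was copied. There are too few links to reach a start node, so we arrive at a primary flag.

Outgoing links are unique, so this primary flag and $t_0$ determine the flag we began with. Thus at most $g_j$ flags of $T$ have level $j$ and time $t_0$. Taking $t_0=\Lambda$ completes the induction. Taking $t_0=\Lambda-1$ and $j=L$ gives the second assertion of the lemma.

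Summing \eqref{eq:primary} and using $f_j\le g_j$ gives $\sum_jg_j\le2s$. A link at level $j$ accounts for at most $K_j$ copied flags, and $K_j/\tau_{j-1}=200R^2$. Therefore
\[
|T|\le\sum_jg_j+Rs+200R^2\sum_jf_j\le2s+Rs+400R^2s\le401R^2s .\qedhere
\]
\end{proof}

\subsection{Setting One Pointer}

\begin{lemma}\label{lem:pointer}
Let $(T,\pi)$ be a configuration of cost at most $2m$. Let $D$ be a set of blocks that contains $T$ and contains a switch of every node in $\dom\,\pi$. Let $u_1\notin\dom\,\pi$ be a non-final node of level $1$.

Then there is a family $(Y_p)\in\Fam$ such that the following holds for all but at most $2|D|$ indices $p$. The set $Y_p$ is disjoint from $D$, the pair
\[
\big(T\cup Y_p,\ \pi\cup\{u_1\mapsto u_1^p\}\big)
\]
is a configuration, and every flag of $Y_p$ is supported in it.
\end{lemma}

\begin{proof}
We construct the data of Section~\ref{sec:batches}. Let $u_2,\dots,u_L$ be the ancestors of $u_1$, and put $T_1=T(u_1)$. Given $T_i$, apply the first of the following cases that fits.
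\begin{enumerate}
\item If $u_i$ has time less than $\Lambda-1$, stop with $I=i$.
\item If $i=L$, stop with $I=L$, and let $o$ be a colour outside $T(u_L)$. Such a colour exists by Lemma~\ref{lem:count}.
\item If $|T_i|\ge\tau_i$ and $u_{i+1}$ has an outgoing link, stop with $I=i$, and let $o$ be the target of that link.
\item If $|T_i|\ge\tau_i$, continue with $T_{i+1}=T(u_{i+1})$.
\item Otherwise, continue with $T_{i+1}=\{c\in T(u_{i+1}):\Gamma_{i+1}(c)\subseteq T_i\}$.
\end{enumerate}

Call $u_1^p,\dots,u_I^p$ the \emph{new nodes} for $p$. Discard $p$ if $D$ contains a block of a new node, or a block of a node in a walk owned by a new node. A block determines its node and the owner of that node's walk, and each of these has at most one name. So at most $2|D|$ indices are discarded.

Fix an index $p$ that remains. Then $Y_p\cap D=\emptyset$, and the new nodes had no flags in $T$. After the update, $u_i^p$ has exactly the colours $T_i$, and no other node changes. The flags of $u_1^p$ are supported by (R1). Those of $u_{i+1}^p$ are supported by (R3) in case~4 and by (R2) in case~5.

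We check closure under the rules. Rule (R1) holds for the new value of $\pi$. It still holds for the old values, because $u_1^p\notin\dom\,\pi$. An instance of (R2) or (R3) can acquire new premises only if $u$ or $v$ is a new node.
\begin{itemize}
\item If $u$ is new, the walk that it owns contains no new node and no flag of $T$. So $T(v)=\emptyset$, and neither rule applies.
\item If $v=u_i^p$ with $i<I$, the conclusions hold by the choice of $T_{i+1}$.
\item If $v=u_I^p$ is final and $I<L$, we stopped in case~3. There was already a link from $u_{I+1}$ to $o$, so $T(u_{I+1})\subseteq T(o)$.
\end{itemize}

Condition (C1) is preserved. A new heavy node either has the same output as the existing heavy nodes of its walk (case~3), or is the only heavy node of its walk (case~4). Condition (C2) is at stake only in case~2, where $T_L\subseteq T(u_L)$ and $o\notin T(u_L)$.
\end{proof}

\section{From the Adversary to a Width Lower Bound}\label{sec:width}

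In this section every space $W$ of forms has dimension at most $\theta m$. For a set $D$ of blocks, put $\kappa_W(D)=\dim(W\cap V_D)$. By (E1), if $|D|\le t$ then
\begin{equation}\label{eq:kappa}
\kappa_W(D)=\dim W+b|D|-\dim(W+V_D).
\end{equation}

\begin{definition}
For $\eta\ge\theta$, a set $D$ is \emph{$\eta$-safe} for $W$ if
\[
\kappa_W(D\cup Z)\le\kappa_W(D)+\eta|Z|
\]
for every set $Z$ of blocks disjoint from $D$.
\end{definition}

Since $\kappa_W\le\theta m$, the inequality holds automatically when $|Z|\ge m$.

\begin{definition}\label{def:alive}
An affine space $A$ of codimension at most $\theta m$ is \emph{alive with $s$ seeds} if there are a point $a\in A$, a configuration $(T,\pi)$ and a set $\Sigma$ of at most $s$ blocks such that, with $D=\Sigma\cup T$, the following hold.
\begin{enumerate}
\item Every flag of $T\setminus\Sigma$ is supported, and $\dom\,\pi$ is the set of nodes that have a switch in $\Sigma$.
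\item The point $a$ \emph{agrees} with $(T,\pi)$ on $D$. That is, a flag in $D$ is true at $a$ exactly when it belongs to $T$, and a switch $r(u,i)\in D$ is true at $a$ exactly when $\pi(u)=u^{(i')}$ for some $i'\ge i$.
\item $D$ is $\theta$-safe for $W(A)$.
\end{enumerate}
\end{definition}

By the first condition, the configuration has cost at most $|\Sigma|$. When $|\Sigma|\le2m$, Lemma~\ref{lem:count} gives $|D|\le804R^2m$, and hence
\begin{equation}\label{eq:room}
|D|+m+2K\le t .
\end{equation}
This justifies every use of (E1) and \eqref{eq:kappa} below.

\subsection{Axioms and Weakening}

\begin{lemma}\label{lem:axiom}
The falsifying space of a clause of $\Psi$ is not alive with $m$ seeds.
\end{lemma}

\begin{proof}
Suppose it is, and call it $A$. The space $W(A)$ contains all forms of the blocks of the corresponding axiom. If one of these blocks were outside $D$, adding it would raise $\kappa_{W(A)}$ by at least $b>\theta$, by (E1). So all of them lie in $D$.

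The point $a$ agrees with a configuration on these blocks. By (R1), (R2) or (C2), it therefore satisfies the axiom. For (A1), note that at least one of $r(u,i)$ and $r(u,i+1)$ is a switch and not a constant, so $\pi(u)$ is defined. But every point of $A$ violates the axiom.
\end{proof}

\begin{lemma}\label{lem:weaken}
If $A$ is alive with $2m$ seeds and $A\subseteq A'$, then $A'$ is alive with $m$ seeds.
\end{lemma}

\begin{proof}
Let $a,T,\pi,\Sigma,D$ be as in Definition~\ref{def:alive}. Write $W=W(A)$ and $W'=W(A')\subseteq W$. We keep the point $a$ and grow a set $\Sigma'\subseteq D$, starting from $\emptyset$. At each stage:
\begin{itemize}
\item $\pi'$ is the restriction of $\pi$ to the nodes with a switch in $\Sigma'$;
\item $T'$ is the closure of $T\cap\Sigma'$ under the rules for $\pi'$;
\item $D'=\Sigma'\cup T'$.
\end{itemize}
Then $D'\subseteq D$, the pair $(T',\pi')$ is a configuration, and the first two conditions of Definition~\ref{def:alive} hold.

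Suppose $D'$ is not $\theta$-safe for $W'$, and let $Z$ be a violating set. Then $|Z|<m$. Write $Z_1=Z\cap D$ and $Z_2=Z\setminus D$. By (E1), $V_{D'\cup Z}\cap V_D=V_{D'\cup Z_1}$. So the natural map
\[
(W'\cap V_{D'\cup Z})\big/(W'\cap V_{D'\cup Z_1})\ \longrightarrow\ (W\cap V_{D\cup Z_2})\big/(W\cap V_D)
\]
is injective. Its target has dimension at most $\theta|Z_2|$, because $D$ is $\theta$-safe for $W$. It follows that
\[
\kappa_{W'}(D'\cup Z_1)>\kappa_{W'}(D')+\theta|Z_1| .
\]
Add $Z_1$ to $\Sigma'$ and repeat.

The set $D'$ only grows, and $\kappa_{W'}(D')$ increases by more than $\theta$ for each block added to $\Sigma'$. Since $\kappa_{W'}\le\theta m$, the process stops with $|\Sigma'|\le m$. At that point $D'$ is $\theta$-safe for $W'$.
\end{proof}

\subsection{Queries}

\begin{lemma}\label{lem:query}
Let $A$ be alive with $m$ seeds, with $\codim A<\theta m$, and let $\ell$ be a linear form. Then $A\cap\{\ell=\gamma\}$ is alive with $2m$ seeds for some $\gamma\in\F$.
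\end{lemma}

\begin{proof}
Let $a,T,\pi,\Sigma,D$ be as in Definition~\ref{def:alive}. Put $A'=A\cap\{\ell=\ell(a)\}$ and $W=W(A')$, and write $\kappa=\kappa_W$. Adding one form raises each value of $\kappa$ by at most $1$, so $D$ is $(\theta+1)$-safe for $W$. We first extend $\Sigma$, $T$, $\pi$ and $D$, and afterwards choose a new point.

\medskip\noindent\emph{Extending the configuration.} Call a node \emph{pending} if it has a switch in $\Sigma$ but is not in $\dom\,\pi$. Initially no node is pending. Alternate the following two steps, beginning with the first.

\begin{description}
\item[Closing step.] Choose a set $Z$, disjoint from $D$, that maximizes $\kappa(D\cup Z)-\theta|Z|$. Add $Z$ to $\Sigma$ and to $D$. If no node is pending now, stop.
\item[Batch step.] Choose a pending node $u_1$ and apply Lemma~\ref{lem:pointer}. Choose an index $p$ that satisfies its conclusion and is good for $U=W+V_D$. Add $Y_p$ to $T$ and to $D$, and set $\pi(u_1)=u_1^p$.
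\end{description}

In a closing step, comparison with the empty set gives $\theta|Z|\le\kappa(D\cup Z)-\kappa(D)$. Since $\kappa$ is monotone and at most $\theta m$, the closing steps add at most $m$ blocks in total. So $|\Sigma|\le2m$ throughout, and there are at most $m$ batch steps. Every flag of $T\setminus\Sigma$ remains supported, so the cost stays at most $|\Sigma|$ and \eqref{eq:room} always holds.

In a batch step, \eqref{eq:room} gives $\dim U\le\theta m+b|D|\le bt$. By (E2), more than $P/2$ indices are good. Lemma~\ref{lem:pointer} excludes at most $2|D|<P/2$ indices, so a suitable $p$ exists.

After a closing step, $D$ is $\theta$-safe by the maximality of $Z$. After a batch step, it is $(\theta+1)$-safe. To see this, let $D$ denote the set before the step, and let $Z$ be disjoint from $D\cup Y_p$ with $|Z|\le m$. By \eqref{eq:good} and \eqref{eq:kappa},
\[
\kappa(D\cup Y_p\cup Z)\le\kappa(D\cup Z)+|Z|\le\kappa(D)+(\theta+1)|Z|\le\kappa(D\cup Y_p)+(\theta+1)|Z| .
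\]
Thus $D$ is $(\theta+1)$-safe before every closing step. When the process stops, the first and third conditions of Definition~\ref{def:alive} hold.

\medskip\noindent\emph{Choosing the point.} Let $(T,\pi)$ now be the final configuration. We go through the steps again in order and update $a$. At each step, $D$ denotes the set before that step and $U=W+V_D$. We change $a$ without changing the value of any form in $U$. This keeps $a$ in $A'$ and preserves the values of all earlier blocks. Subject to this, we may prescribe the values of any forms that are independent modulo $U$.

At a batch step the forms of $Y_p$ are independent modulo $U$, because $p$ is good. We set them all to $0$, which makes these flags true.

At a closing step $D$ is $(\theta+1)$-safe. By \eqref{eq:kappa}, every $Z'\subseteq Z$ satisfies
\[
\dim(U+V_{Z'})-\dim U\ \ge\ (b-\theta-1)|Z'|=(\theta+2)|Z'| .
\]
Apply Rado's theorem modulo $U$, taking $\theta+2$ copies of the set of forms of each block in $Z$. It gives $\theta+2$ forms from each block, all of them independent modulo $U$.
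\begin{itemize}
\item For a flag in $Z$, set the chosen forms to $1$, which makes it false. This is the required value: the flag was not in $T$ at this step, and later batches avoid it.
\item For a switch in $Z$, set all the chosen forms to the truth value prescribed by the final map $\pi$. They form a majority, since $\theta+2>b/2$.
\end{itemize}
The resulting point lies in $A'$ and agrees with $(T,\pi)$ on the final set $D$.
\end{proof}

\section{Putting Everything Together}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The clauses of $\Psi$ have width at most $6b\Delta$ by construction, and Lemma~\ref{lem:upper} gives the short refutation.

Suppose that $\Psi$ has a refutation of width less than $\theta m$. The falsifying space of the empty clause is $\F^N$. It is alive with $m$ seeds, using the empty configuration and $\Sigma=\emptyset$.

Whenever the falsifying space of a derived line is alive with $m$ seeds, so is that of one of its premises. For a weakening step this is Lemma~\ref{lem:weaken}. For a resolution step it is Lemma~\ref{lem:query} followed by Lemma~\ref{lem:weaken}. Following such premises, we reach a clause of $\Psi$, which contradicts Lemma~\ref{lem:axiom}.
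\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $R=\lceil N^{\epsilon/4}\rceil$, $\beta=N^{-\epsilon/4}$ and $\theta=1$. Then $b=5$, $M=N^{O(1/\epsilon)}$ and $\Delta=O(1/\epsilon^2)$. For large $N$ we have $\Delta\sqrt\beta\le1/5$, and the parameters are admissible. The clauses have width $O(1/\epsilon^2)$, and the refutation has size $N^{O(1/\epsilon)}$. The width lower bound is $m=\Omega(N^{1-3\epsilon/4})$, which is at least $N^{1-\epsilon}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $R=2$, $\beta=2^{-10}$ and $\theta=\lceil\log M\rceil$. Here $M$ depends only on $N$ and $R$, and $\log M=O(\log^2N)$. Then $b\ge\log M$, both $b$ and $\Delta$ are $O(\log^2N)$, and the parameters are admissible for large $N$. The clauses have width $O(\log^4N)$, and the refutation has size $2^{O(\log^4N)}$. The width lower bound is $\theta m=\Omega(\theta N/b)=\Omega(N)$.
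\end{proof}

\begin{thebibliography}{CMSS23}

\bibitem[AI25]{AI25} Y.~Alekseev and D.~Itsykson. Lifting to bounded-depth and regular resolutions over parities via games. STOC 2025.

\bibitem[BC25]{BC25} S.~K.~Bhattacharya and A.~Chattopadhyay. Exponential lower bounds on the size of ResLin proofs of nearly quadratic depth. arXiv preprint, July 2025.

\bibitem[BCD24]{BCD24} S.~K.~Bhattacharya, A.~Chattopadhyay and P.~Dvo\v{r}\'ak. Exponential separation between powers of regular and general resolution over parities. CCC 2024.

\bibitem[BG01]{BG01} M.~L.~Bonet and N.~Galesi. Optimality of size-width tradeoffs for resolution. \emph{Computational Complexity} 10(4), 2001.

\bibitem[BI25]{BI25} F.~Byramji and R.~Impagliazzo. Lower bounds for the bit pigeonhole principle in bounded-depth resolution over parities. ECCC TR25-118, 2025, and its later revisions.

\bibitem[BN20]{BN20} C.~Berkholz and J.~Nordstr\"om. Supercritical space-width trade-offs for resolution. \emph{SIAM Journal on Computing} 49(1), 2020.

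\bibitem[Bra26]{Bra26} K.~Braun. An exponential lower bound for the bit pigeonhole principle in resolution over parities. arXiv:2609.23015, 2026.

\bibitem[BW01]{BW01} E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{Journal of the ACM} 48(2), 2001.

\bibitem[CD25]{CD25} A.~Chattopadhyay and P.~Dvo\v{r}\'ak. Super-critical trade-offs in resolution over parities via lifting. CCC 2025; ECCC TR24-132.

\bibitem[CMSS23]{CMSS23} A.~Chattopadhyay, N.~S.~Mande, S.~Sanyal and S.~Sherif. Lifting to parity decision trees via stifling. ITCS 2023.

\bibitem[EGI24]{EGI24} K.~Efremenko, M.~Garl\'{\i}k and D.~Itsykson. Lower bounds for regular resolution over parities. STOC 2024.

\bibitem[EI25]{EI25} K.~Efremenko and D.~Itsykson. Amortized closure and its applications in lifting for resolution over parities. CCC 2025.

\bibitem[GK18]{GK18} M.~Garl\'{\i}k and L.~A.~Ko{\l}odziejczyk. Some subsystems of constant-depth Frege with parity. \emph{ACM Transactions on Computational Logic} 19(4), 2018.

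\bibitem[IK26]{IK26} D.~Itsykson and A.~Knop. Supercritical tradeoff between size and depth for resolution over parities. ITCS 2026.

\bibitem[IPS26]{IPS26} D.~Itsykson, V.~Podolskii and A.~Shekhovtsov. Resolution width lifts to near-quadratic-depth $\reslin$ size. CCC 2026; ECCC TR26-018.

\bibitem[IS14]{IS14} D.~Itsykson and D.~Sokolov. Lower bounds for splittings by linear combinations. MFCS 2014.

\bibitem[Kha22]{Kha22} E.~Khaniki. On proof complexity of resolution over polynomial calculus. \emph{ACM Transactions on Computational Logic} 23(3), 2022.

\bibitem[KST07]{KST07} J.~Kraj\'{\i}\v{c}ek, A.~Skelley and N.~Thapen. NP search problems in low fragments of bounded arithmetic. \emph{Journal of Symbolic Logic} 72(2), 2007.

\bibitem[Pan26]{Pan26} S.~Pang. A degree--size relation for resolution over polynomials. arXiv:2610.00837, 2026.

\bibitem[Rad42]{Rad42} R.~Rado. A theorem on independence relations. \emph{Quarterly Journal of Mathematics} 13, 1942.

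\bibitem[Raz16]{Raz16} A.~A.~Razborov. A new kind of tradeoffs in propositional proof complexity. \emph{Journal of the ACM} 63(2), 2016.

\bibitem[Tha16]{Tha16} N.~Thapen. A trade-off between length and width in resolution. \emph{Theory of Computing} 12(5), 2016.

\end{thebibliography}

\end{document}
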